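\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=2cm,bottom=2cm,left=2.5cm,right=2cm]{geometry}
\usepackage{enumitem}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\GS}{G_{\Q,\Sigma}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\ff}{\mathsf{f}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
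\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Mat}{Mat}

\title{Minimal Selmer ranks for all odd symmetric powers\\ of a non-CM elliptic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the central Bloch--Kato Selmer rank of every odd symmetric power of an elliptic curve without complex multiplication. For the curve $E: y^2+xy+y=x^3+x^2+3x-5$ of conductor $338$ and every odd $n\ge 1$, we prove that
\[
\dim H^1_f\Bigl(\Q,\ \Sym^nV_3E\bigl(\tfrac{1-n}{2}\bigr)\Bigr)=
\begin{cases}
1& n\equiv \pm1 \pmod 8,\\
0& n\equiv \pm3 \pmod 8.
\end{cases}
\]
These are the smallest values compatible with the root numbers. The same formula holds for infinitely many non-CM newforms. To our knowledge, these ranks were not previously known to be bounded for any non-CM elliptic curve or newform. We deduce the result from a finite criterion for ordinary, residually dihedral representations with a Steinberg prime. The proof uses a lattice in the symmetric power on which the tame relation at the Steinberg prime is incompatible with global reciprocity, on every residual summand but one.
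\end{abstract}

\tableofcontents

\section{Introduction}
Let $p$ be an odd prime, let $\varepsilon$ be the $p$-adic cyclotomic character, and let $\omega$ be its reduction modulo $p$. Let $\Sigma$ be a finite set of places containing $p$ and $\infty$, and let $\GS$ be the Galois group of $\Q$ with ramification restricted to $\Sigma$. We fix a decomposition group $G_q$ at each prime $q$. Consider a continuous representation
\[
\rho:\GS\to \GL_2(\Z_p),\qquad \det\rho=\varepsilon,
\]
with reduction $\overline\rho$ and underlying space $V=\Q_p^2$. For $m\ge 1$, put
\[
V_m:=(\Sym^{2m-1}V)(1-m),\qquad d_m:=\dim_{\Q_p}H^1_f(\Q,V_m).
\]
Thus $V_m\cong V_m^\vee(1)$ is the central twist of the $(2m-1)$st symmetric power, and $d_m$ is the rank of its Selmer group in the sense of Bloch and Kato~\cite{BK}.

We impose four hypotheses on the shape of $\rho$.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} Every matrix in the image of $\overline\rho$ is diagonal or antidiagonal, and both kinds occur. We write $K$ for the quadratic field over which $\overline\rho$ is diagonal, $\psi,\psi':G_K\to\F_p^\times$ for the two diagonal entries, and $\psi_j:=\psi^j\psi'^{\,1-j}$ for $j\in\Z$.
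\item\label{A2} The restriction $\rho|_{G_p}$ is de Rham and upper triangular, with diagonal entries $\varepsilon^{\kappa}\alpha^{-1}$ and $\varepsilon^{1-\kappa}\alpha$, where $\kappa\ge1$ is an integer and $\alpha$ is unramified. In particular $G_p\subseteq G_K$. None of the $\psi_j$ is trivial on $G_p$.
\item\label{A3} There is a prime $\ell\neq p$, inert in $K$, with $\ell\not\equiv-1\pmod{p^2}$, at which $\rho \bmod p^2$ is ramified and
\[
V|_{G_\ell}\cong\begin{pmatrix}\lambda\varepsilon&*\\0&\lambda\end{pmatrix}.
\]
Here $\lambda$ is the unramified character sending Frobenius to a sign $a\in\{\pm1\}$.
\item\label{A4} For every prime $q\in\Sigma\setminus\{p,\ell\}$, the group $\overline\rho(G_q)$ contains $-1$.
\end{enumerate}
Let $M_j:=\Ind_K^\Q\psi_j$. Its restriction to $G_p$ is $\psi_j\oplus\psi_{1-j}$. These two characters are distinct, because their product $\omega$ is surjective on $G_p$. Set
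\[
S_j:=\Ker\bigl(H^1(\GS,M_j)\to H^1(\Q_p,\psi_{1-j})\bigr),
\]
and let $s_j$ be the dimension of the subspace of classes in $S_j$ that are unramified at $\ell$. Both depend only on $j$ modulo $p-1$. Our last hypothesis is therefore a finite condition.
\begin{enumerate}[label=(A\arabic*),start=5]
\item\label{A5} For $1\le j\le p-1$, the restriction map $S_j\to H^1(\Q_\ell,M_j)$ is injective.
\end{enumerate}

\begin{theorem}[Main theorem]\label{thm:main}
Assume \textup{\ref{A1}--\ref{A5}}. Then for every $m\ge1$,
\[
d_m\le 1\qquad\text{and}\qquad d_m\equiv \frac{1+a}{2}+s_1+\dots+s_m \pmod 2.
\]
\end{theorem}

Theorem~\ref{thm:main} is proved in \S\ref{sec:bound}, and the argument is outlined in \S\ref{ssec:ideas}. We first describe the problem that it addresses, and the curves and forms to which we apply it.

\subsection{Motivation and main results}
Let $E/\Q$ be an elliptic curve. For odd $n$, let $r_E(n)$ be the order of vanishing of $L(\Sym^nE,s)$ at the central point. It is defined for all $n$ by the work of Newton and Thorne~\cite{NT21}. The Bloch--Kato conjecture predicts that $r_E(2m-1)=d_m$ for $V=V_pE$ and every $p$.

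The whole sequence $r_E(n)$ enters Sarnak's analysis~\cite{Sarnak} of the bias in the signs of the Frobenius traces, which was pursued by Mazur and Stein~\cite{MazurStein}. If $E$ has complex multiplication, then $L(\Sym^nE,s)$ is a product of $(n+1)/2$ Hecke $L$-functions, and each factor of sign $-1$ contributes a central zero. Without complex multiplication there is no such factorization, and one expects $r_E(n)$ to stay small. It need not always be $0$ or $1$: Martin and Watkins~\cite{MW} found apparent double zeros for $n=7,9,11$ and $13$. On the Selmer side, the first question is the following.

\begin{problem}\label{prob:bounded}
Is there an elliptic curve over $\Q$, or a newform, without complex multiplication, for which the sequence $(d_m)_{m\ge1}$ is bounded for some $p$? Can $d_m$ be as small as the root number permits for all $m$?
\end{problem}

The earlier work known to us either fixes the power or concerns a different cohomology group. The symmetric cube was studied by Buhler, Schoen and Top~\cite{BST}. Euler system methods, as in Loeffler and Zerbes~\cite{LZ}, deduce the vanishing of a Selmer group for a fixed power from the nonvanishing of an $L$-value. Newton and Thorne~\cite{NT23} treat all even symmetric powers at once, in motivic weight zero, where they occur in adjoint representations. Zehavi~\cite[Theorem~1.1]{Zehavi}, in the case of genus one, bounds the dimension of $H^2(\GS,-)$ by a constant on all twisted symmetric powers whose weight avoids a finite set.

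A bound on $H^2$ does not bound $d_m$. Even if $H^2(\GS,V_m)=0$, the Selmer group is the intersection of two $m$-dimensional subspaces of the $2m$-dimensional space $H^1(\Q_p,V_m)$. One has to show that they are nearly transverse for every $m$.

\paragraph{Our main results.}
We answer both parts of Problem~\ref{prob:bounded} affirmatively.

\begin{theorem}\label{thm:338}
Let $E$ be the curve $y^2+xy+y=x^3+x^2+3x-5$, with $j$-invariant $1331/8$, and let $V=V_3E$. Then, writing $n=2m-1$,
\begin{equation}\label{eq:338}
d_m=\begin{cases}1& n\equiv\pm1\pmod 8,\\ 0& n\equiv\pm3\pmod 8.\end{cases}
\end{equation}
For the quadratic twist of $E$ by $13$, the two cases are interchanged. For both curves and every $m$, the root number of the $(2m-1)$st symmetric power equals $(-1)^{d_m}$.
\end{theorem}

These are the curves 338e1 and 338d1 in Cremona's notation. The hypotheses of Theorem~\ref{thm:main} survive a small ordinary deformation, and this gives infinitely many further examples.

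\begin{corollary}\label{cor:newforms}
There is an integer $N$ such that, for every positive $k\equiv 2\pmod{4\cdot3^N}$, some non-CM newform in $S_k(\Gamma_0(338))$ has a self-dual $3$-adic representation $V$ satisfying~\eqref{eq:338} for all $m\ge1$.
\end{corollary}

For elliptic curves at $p=3$, hypothesis \ref{A5} follows from the vanishing of one classical Selmer group.

\begin{corollary}\label{cor:criterion}
Let $E/\Q$ be an elliptic curve with minimal discriminant $\Delta$. Suppose that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $E$ has two conjugate subgroups of order $3$, defined over a quadratic field $K$ in which $3$ splits;
\item $E$ has good reduction at $3$, and $a_3(E)\equiv-1\pmod 3$;
\item $E$ has multiplicative reduction at a prime $\ell$ inert in $K$, and $9$ divides neither $\ell+1$ nor $\operatorname{ord}_\ell\Delta$;
\item at every other bad prime $q$, some element of $G_q$ acts as $-1$ on $E[3]$;
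\item the $3$-Selmer group of $E$ over $\Q(\sqrt{-3})$ is zero.
\end{enumerate}
Then $V=V_3E$ satisfies $d_m\le1$ for all $m\ge1$.
\end{corollary}

\begin{remark}[Scope]
We do not prove boundedness for an arbitrary non-CM curve, and we prove nothing about the analytic ranks $r_E(n)$. The theorems of Skinner--Urban~\cite{SU} and Wan~\cite{Wan} pass from a trivial Selmer group to a nonzero central value. As stated in~\cite{Wan}, however, they require residual irreducibility, which fails here for $m\ge2$.
\end{remark}

\subsection{Proof ideas}\label{ssec:ideas}

\subsubsection{The upper bound}
\textbf{Step I.} We use Galois-stable lattices in $V_m$ whose reduction is $M_1\oplus\dots\oplus M_m$, compatibly with the ordinary filtration at $p$. A Selmer class then reduces to a tuple $(z_1,\dots,z_m)$ with $z_j\in S_j$. Each $S_j$ is a line, so this alone gives only $d_m\le m$.

\textbf{Step II.} The space $H^1(\Q_\ell,M_j)$ is a hyperbolic plane, with an unramified coordinate $U_j$ and a ramified coordinate $R_j$. Global reciprocity makes $z_j$ isotropic at $\ell$. Hence at least one of its two coordinates vanishes.

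\textbf{Step III.} The tuple lifts to characteristic zero, so it satisfies the tame relation at $\ell$ modulo $p^2$. After division by $p$, this becomes a linear equation whose coefficients lie in the Lie algebra of $\GL_2$. We choose the lattice so that the root operators carry $M_j$ to $M_{j-1}$ with coefficient exactly $1$, whatever the values of $j$ and $m$ modulo $p$. If the first nonzero component $z_j$ has $j\ge2$, the equation then says that $U_j$ vanishes if and only if $R_j$ does. By Step~II both vanish, contrary to \ref{A5}. The tuple is therefore determined by $z_1$.

Step~III lets a congruence subgroup act through the enveloping algebra, divides by a power of $p$, and reduces. This way of obtaining bounds uniform in the highest weight was used by Fu~\cite{Fu}, building on Ardakov and Wadsley~\cite{AW}, and for Galois cohomology by Zehavi~\cite{Zehavi}. We need only its first-order case, which we prove directly.

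\subsubsection{The parity}
The lattice of Step~III is in general not self-dual. To find the parity of $d_m$, we use a second lattice that is self-dual and has the same reduction. Flach's pairing~\cite{Flach} reduces the question to the relative position of three Lagrangian subspaces at $\ell$. This is the method of Mazur and Rubin~\cite{MR}, in the language of quadratic spaces of~\cite{PR,KMR}. The local constant that occurs is a case of those computed by Nekov\'a\v{r}~\cite{Nekovar}. We include a short direct calculation of it.

\subsection{Plan of paper}
\begin{itemize}
\item In \S\ref{sec:residual} we construct the two lattices and study the residual Selmer groups.
\item In \S\ref{sec:bound} we prove the upper bound and the parity formula, and hence Theorem~\ref{thm:main}.
\item In \S\ref{sec:examples} we prove Corollary~\ref{cor:criterion}, Theorem~\ref{thm:338} and Corollary~\ref{cor:newforms}. The calculations there can be checked by hand.
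\end{itemize}

\section{From symmetric powers to residual Selmer groups}\label{sec:residual}
Throughout \S\S\ref{sec:residual}--\ref{sec:bound} we assume \ref{A1}--\ref{A5} and fix $m\ge1$. This section has three parts.
\begin{enumerate}
\item In \S\ref{ssec:lattices} we construct the lattices.
\item In \S\ref{ssec:local} we describe the local conditions.
\item In \S\ref{ssec:lines} we determine the image of $S_j$ at $\ell$.
\end{enumerate}

\subsection{Two lattices in the symmetric power}\label{ssec:lattices}
Let $x,y$ be the standard basis of $V$. Since $\det\rho=\varepsilon$, the Galois action on $V_m$ comes from the algebraic representation $\Sym^{2m-1}\otimes\det^{1-m}$ of $\GL_2$. This representation has the basis
\[
w_j:=x^{m-1+j}y^{m-j},\qquad 1-m\le j\le m,
\]
and $\operatorname{diag}(t,t')$ acts on $w_j$ by $t^jt'^{\,1-j}$. Put
\[
\ee=\begin{pmatrix}0&1\\0&0\end{pmatrix},\quad
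\ff=\begin{pmatrix}0&0\\1&0\end{pmatrix}\in\mathfrak{gl}_2,\qquad
\mathsf s=\begin{pmatrix}0&1\\1&0\end{pmatrix}\in\GL_2.
\]
Then $\mathsf s\,\ee\,\mathsf s^{-1}=\ff$, and
\begin{equation}\label{eq:action}
\ee w_j=(m-j)w_{j+1},\qquad \ff w_j=(m-1+j)w_{j-1},\qquad \mathsf s w_j=(-1)^{m-1}w_{1-j}.
\end{equation}
Write $F^+V_m$ for the span of $w_1,\dots,w_m$. It is stable under $G_p$ by \ref{A2}. We use $F^+$ also for the induced submodule of a lattice or of its quotients.

Let $\cO$ be the ring of integers of a finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $\F$. A bar denotes reduction modulo $\varpi$.

\begin{definition}\label{def:adapted}
An \emph{adapted lattice} is an $\cO$-lattice of the form
\[
\Lambda=\bigoplus_{j=1}^m(\cO v_j\oplus\cO v_j'),\qquad v_j=c_jw_j,\quad v_j'=\mathsf s v_j,\quad c_j\in\cO[1/p]^\times,
\]
such that $\ee v_j$ and $\ff v_j$ belong to $\Lambda$ for $1\le j\le m$.
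\end{definition}

By~\eqref{eq:action} we always have $\ee v_m=0$ and $\ff v_1=(-1)^{m-1}m\,v_1'$. The condition therefore concerns only the ratios $c_j/c_{j-1}$.

\begin{lemma}\label{lem:adapted}
Let $\Lambda$ be an adapted lattice.
\begin{enumerate}
\item $\Lambda$ is stable under $\mathfrak{gl}_2(\Z_p)$. For $X\in\mathfrak{gl}_2(\Z_p)$, the group element $\exp(pX)$ preserves $\Lambda$ and acts on $\Lambda/p^2\Lambda$ as $1+pX$.
\item $\Lambda$ is Galois stable, and $\overline\Lambda\cong\bigoplus_{j=1}^m M_j\otimes\F$, where the $j$th summand has basis $\overline v_j,\overline v_j'$.
\item The subspace $F^+\overline\Lambda$ is the sum of the lines $\F\overline v_j$, and $G_p$ acts on the $j$th line by $\psi_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Diagonal elements of $\mathfrak{gl}_2(\Z_p)$ act on the basis by scalars in $\Z_p$. We also have $\ee v_j'=\mathsf s\ff v_j$ and $\ff v_j'=\mathsf s\ee v_j$. This proves stability under the Lie algebra. The element $\exp(pX)$ acts by $\sum_i p^iX^i/i!$, where $X$ now denotes the operator on $V_m$. Since $p$ is odd, $p^i/i!\in p^2\Z_p$ for $i\ge2$. This proves (1).

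By \ref{A1}, each element of the image of $\rho$ is a monomial matrix over $\Z_p$ times an element of $1+p\Mat_2(\Z_p)=\exp(p\,\mathfrak{gl}_2(\Z_p))$. The first factor preserves each $\cO v_j\oplus\cO v_j'$. The second preserves $\Lambda$ and acts trivially on $\overline\Lambda$. Thus $G_K$ acts on $\overline v_j$ by $\psi_j$, while its nontrivial coset exchanges the lines $\F\overline v_j$ and $\F\overline v_j'$. This gives (2) and (3).
\end{proof}

\paragraph{The lattice $\cL$.}
Take $\cO=\Z_p$ and $v_j=\ff^{\,m-j}w_m$, so that $c_j=(2m-1)!/(m-1+j)!$. Then
\begin{equation}\label{eq:shift}
\ff v_j=v_{j-1}\quad(2\le j\le m),\qquad \ee v_j=(m-j)(m+j)\,v_{j+1}\quad(1\le j<m).
\end{equation}
These vectors define an adapted lattice, which we call $\cL$. Write $\overline\cL_{\ge j}:=\bigoplus_{i\ge j}M_i$.

\begin{lemma}\label{lem:lowering}
Let $X\in\mathfrak{gl}_2(\Z_p)$ have both off-diagonal entries in $\Z_p^\times$. Let $2\le j\le m$ and $w\in\overline\cL_{\ge j}$. Then the $M_{j-1}$-component of $Xw$ is zero if and only if the $M_j$-component of $w$ is zero.
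\end{lemma}

\begin{proof}
By~\eqref{eq:shift} and its conjugate under $\mathsf s$, the operator $X$ sends $M_i$ into $M_{i-1}\oplus M_i\oplus M_{i+1}$ for $i\ge2$, where the last term is omitted if $i=m$. So only the $M_j$-component of $w$ contributes to the $M_{j-1}$-component of $Xw$. The resulting linear map $M_j\to M_{j-1}$ is
\[
\overline v_j\mapsto X_{21}\,\overline v_{j-1},\qquad \overline v_j'\mapsto X_{12}\,\overline v_{j-1}',
\]
and it is bijective.
\end{proof}

\paragraph{The lattice $\cT$.}
The space $V_m$ has an alternating form with $\langle gv,gw\rangle=\det(g)\langle v,w\rangle$ for $g\in\GL_2$. Its only nonzero values on the basis are
\[
\langle w_j,w_{1-j}\rangle=(-1)^{m-j}\binom{2m-1}{m-j}^{-1}.
\]
Choose $\cO$ containing elements $c_j$ with $c_j^2=\binom{2m-1}{m-j}$ for $1\le j\le m$. For $2\le j\le m$ we have $(c_j/c_{j-1})^2=(m-j+1)/(m+j-1)$. Hence the coefficient of $v_{j-1}$ in $\ff v_j$, and that of $v_j$ in $\ee v_{j-1}$, both have square $(m-j+1)(m+j-1)$. They lie in $\cO$, so we obtain an adapted lattice, which we call $\cT$.

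Since $\langle v_j,v_j'\rangle=\pm1$, the pairing $\cT\times\cT\to\cO(1)$ is perfect. The decomposition $\overline\cT=\bigoplus_j M_j\otimes\F$ is orthogonal.

\subsection{The local conditions}\label{ssec:local}
Inertia at $\ell$ acts unipotently on $V$. The restriction $\rho|_{G_\ell}$ therefore factors through the quotient $\Z_p(1)\rtimes\widehat\Z$ of $G_\ell$. So do all the local cocycles considered below, because the kernel of this quotient has order prime to $p$ and acts trivially. Choose a generator $\tau$ of $\Z_p(1)$ and an arithmetic Frobenius $\sigma$, so that
\[
\sigma\tau\sigma^{-1}=\tau^\ell.
\]

The image of $\overline\rho$ has order prime to $p$, so $\overline\rho(\tau)=1$. By \ref{A3},
\begin{equation}\label{eq:tau}
\rho(\tau)=1+p\nu=\exp(p\nu),\qquad \nu\in\mathfrak{gl}_2(\Z_p)\text{ nilpotent},\quad \nu\not\equiv0\pmod p,
\end{equation}
and $\rho(\sigma)\nu\rho(\sigma)^{-1}=\ell\nu$. As $\ell$ is inert in $K$, the matrix $\overline\rho(\sigma)$ is antidiagonal. Its trace is $a(1+\ell)$ and its determinant is $\ell$. Consequently
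\begin{equation}\label{eq:sigma}
\ell\equiv-1\pmod p,\qquad \overline\rho(\sigma)^2=1.
\end{equation}
On $V_m$, the eigenvalues of $\sigma$ are the numbers $a\ell^j$ with $1-m\le j\le m$. The kernel of $\nu$ on $V_m$ is the eigenline for $a\ell^m$.

\begin{proposition}\label{prop:local}
\leavevmode
\begin{enumerate}
\item For a prime $q\in\Sigma\setminus\{p,\ell\}$, all the groups $H^i(\Q_q,M_j)$ and $H^i(\Q_q,V_m)$ vanish.
\item All the groups $H^i(\Q_\ell,V_m)$ vanish.
\item $H^0(\Q_p,\psi_j)=H^2(\Q_p,\psi_j)=0$ for all $j$, and $H^1_f(\Q_p,V_m)=H^1(\Q_p,F^+V_m)$.
\end{enumerate}
In particular,
\begin{equation}\label{eq:selmer}
H^1_f(\Q,V_m)=\Ker\bigl(H^1(\GS,V_m)\to H^1(\Q_p,V_m/F^+V_m)\bigr).
\end{equation}
\end{proposition}

\begin{proof}
(1) An element with image $-1$ under $\overline\rho$ acts as $-1$ on both $M_j$ and $M_j^\vee(1)$. So $H^0$ vanishes, $H^2$ vanishes by local duality, and $H^1$ vanishes by the Euler characteristic formula. The statement for $V_m$ follows from Lemma~\ref{lem:adapted} and Nakayama's lemma.

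(2) Frobenius acts on the inertia invariants by $a\ell^m\neq1$, so $H^0=0$. Self-duality gives $H^2=0$, and then $H^1=0$.

(3) The first assertion follows from \ref{A2} and the identity $\omega\psi_j^{-1}=\psi_{1-j}$. It implies that $H^0$ and $H^2$ vanish for $F^+V_m$, for $V_m$, and for their quotient. Hence $H^1(\Q_p,F^+V_m)$ has dimension $m$ and injects into $H^1(\Q_p,V_m)$.

Normalize $\varepsilon$ to have Hodge--Tate weight $1$. The graded piece of $V_m$ corresponding to $w_j$ has weight $(2\kappa-1)j+1-\kappa$, which is positive exactly when $j\ge1$. For a de Rham representation with no invariants, $\dim H^1_f$ is the number of positive Hodge--Tate weights~\cite[Corollary~3.8.4]{BK}. Thus $H^1_f(\Q_p,F^+V_m)$ and $H^1_f(\Q_p,V_m)$ both have dimension $m$. The former is contained in the latter and in $H^1(\Q_p,F^+V_m)$, so all three spaces coincide.
\end{proof}

\subsection{The residual Selmer groups at \texorpdfstring{$\ell$}{l}}\label{ssec:lines}
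By~\eqref{eq:sigma}, $\sigma$ acts on $M_j$ as an involution exchanging two lines. Hence $M_j=M_j^+\oplus M_j^-$, where $M_j^\pm$ is the line on which $\sigma=\pm1$. The determinant of $M_j$ agrees with $\omega$ on $G_K$ and on $\sigma$. So $M_j$ has a perfect alternating pairing with values in $\F_p(1)$, and the associated local Tate pairings on $H^1$ are symmetric.

The index two subgroup topologically generated by $\sigma^2$ and $\tau$ acts trivially on $M_j$. Since $\ell^2\equiv1\pmod p$, a homomorphism from this subgroup to $M_j$ may take arbitrary values on $\sigma^2$ and $\tau$. Taking invariants under $\sigma$, and using $\ell\equiv-1\pmod p$, we obtain an isomorphism
\begin{equation}\label{eq:coordinates}
H^1(\Q_\ell,M_j)\xrightarrow{\ \sim\ }M_j^+\oplus M_j^-,\qquad [c]\mapsto\bigl(c(\sigma^2),c(\tau)\bigr).
\end{equation}
It takes $H^1(\Q_\ell,M_j^\pm)$ to $M_j^\pm$, and the unramified classes to $M_j^+$. We use the same coordinates on $H^1(\Q_\ell,\overline\Lambda)=\overline\Lambda^+\oplus\overline\Lambda^-$ for an adapted lattice $\Lambda$.

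\begin{proposition}\label{prop:lines}
Each $S_j$ has dimension one. Under~\eqref{eq:coordinates}, it maps isomorphically onto $M_j^+$ if $s_j=1$, and onto $M_j^-$ if $s_j=0$.
\end{proposition}

\begin{proof}
The local conditions defining $S_j$ away from $\ell$ are their own orthogonal complements. At $p$ the condition is the summand $H^1(\Q_p,\psi_j)$. At the other places of $\Sigma\setminus\{\ell\}$ the local $H^1$ is zero. Outside $\Sigma$ the condition is the unramified one. By Poitou--Tate duality, the image of $S_j$ in $H^1(\Q_\ell,M_j)$ is therefore its own orthogonal complement, and so it is an isotropic line.

The lines $H^1(\Q_\ell,M_j^\pm)$ are isotropic, since the alternating pairing vanishes on $M_j^\pm$. A nondegenerate symmetric plane in odd characteristic has at most two isotropic lines. So the image of $S_j$ is one of these two, and \ref{A5} finishes the proof.
\end{proof}

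\section{A uniform bound on the Selmer rank, and its parity}\label{sec:bound}
This section contains the proof of Theorem~\ref{thm:main}.
\begin{enumerate}
\item In \S\ref{ssec:relation} we find an equation satisfied by the residual classes that lift at $\ell$.
\item In \S\ref{ssec:upper} we use it to prove that $d_m\le1$.
\item In \S\ref{ssec:parity} we compute $d_m$ modulo $2$.
\end{enumerate}

\subsection{The tame relation to first order}\label{ssec:relation}
The eigenvalues $a\ell$ and $a$ of $\rho(\sigma)$ are distinct modulo $p$. The projector onto the $a\ell$-eigenline is therefore integral. It is given by
\[
\Pi:=\frac{\rho(\sigma)-a}{a(\ell-1)}\in\Mat_2(\Z_p).
\]
Put $t:=p^{-1}\log(\ell^2)$ and $Y:=t\Pi\in\mathfrak{gl}_2(\Z_p)$, so that
\begin{equation}\label{eq:Y}
\rho(\sigma^2)=\exp(pY).
\end{equation}

\begin{lemma}\label{lem:units}
The off-diagonal entries of $Y$ and of $\nu$ are $p$-adic units.
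\end{lemma}

\begin{proof}
By~\eqref{eq:sigma} and \ref{A3}, $p$ divides $\ell^2-1$ exactly once, so $t$ is a unit. The off-diagonal entries of $\rho(\sigma)$ are units because $\overline\rho(\sigma)$ is antidiagonal. This proves the claim for $Y$.

The matrix $\overline\nu$ is nonzero and nilpotent. If one of its off-diagonal entries vanished, it would be strictly triangular, and its image would be a coordinate axis. But its image is stable under $\overline\rho(\sigma)$, which exchanges the two axes.
\end{proof}

\begin{lemma}\label{lem:relation}
Suppose that $(U,R)\in H^1(\Q_\ell,\overline\cL)$ is the reduction of a class in $H^1(\Q_\ell,\cL)$. Then
\begin{equation}\label{eq:relation}
\nu U=YR-tR\qquad\text{in }\overline\cL.
\end{equation}
Here $\nu$ and $Y$ act through the Lie algebra, and $t$ acts as a scalar.
\end{lemma}

\begin{proof}
Let $c$ be a cocycle with values in $\cL$ that lifts the class. Evaluating $c$ on both sides of $\sigma^2\tau=\tau^{\ell^2}\sigma^2$ gives
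\[
(\tau^{\ell^2}-1)\,c(\sigma^2)=\Bigl(\sigma^2-\sum_{i=0}^{\ell^2-1}\tau^i\Bigr)c(\tau).
\]
We compute the operators on $\cL/p^2\cL$, using Lemma~\ref{lem:adapted}(1), \eqref{eq:tau} and~\eqref{eq:Y}. Since $\ell^2\equiv1\pmod p$,
\[
\tau^{\ell^2}-1\equiv p\nu,\qquad \sigma^2\equiv1+pY,\qquad
\sum_{i=0}^{\ell^2-1}\tau^i\equiv\ell^2+\frac{\ell^2(\ell^2-1)}{2}\,p\nu\equiv1+pt.
\]
Thus $p\,\nu\,c(\sigma^2)\equiv p\,(Y-t)\,c(\tau)\pmod{p^2\cL}$. Dividing by $p$ gives~\eqref{eq:relation}.
\end{proof}

\subsection{The upper bound}\label{ssec:upper}

\begin{proposition}\label{prop:upper}
We have $d_m\le1$.
\end{proposition}

\begin{proof}
Put
\[
\mathcal H:=\Ker\bigl(H^1(\GS,\cL)\to H^1(\Q_p,\cL/F^+\cL)\bigr).
\]
Both cohomology groups are finitely generated over $\Z_p$. They are torsion free, since neither $\overline\cL$ nor $\overline\cL/F^+\overline\cL$ has $G_p$-invariants. Hence $\mathcal H$ is a saturated submodule of $H^1(\GS,\cL)$, and it is free of rank $d_m$ by~\eqref{eq:selmer}. Reduction therefore embeds $\mathcal H/p\mathcal H$ in $H^1(\GS,\overline\cL)$. By Lemma~\ref{lem:adapted}, we obtain an injection
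\[
\mathcal H/p\mathcal H\hookrightarrow S_1\oplus\dots\oplus S_m.
\]
Since $\dim S_1=1$, it is enough to show that its composite with the projection to $S_1$ is still injective.

Suppose that $(z_1,\dots,z_m)$ is a nonzero element of the image with $z_1=0$. Let $j\ge2$ be the least index with $z_j\ne0$. Write $(U_i,R_i)$ for the coordinates~\eqref{eq:coordinates} of $z_i$ at $\ell$. Then $U=\sum_iU_i$ and $R=\sum_iR_i$ lie in $\overline\cL_{\ge j}$ and satisfy~\eqref{eq:relation}.

The term $tR$ has no component in $M_{j-1}$, so $\nu U$ and $YR$ have the same $M_{j-1}$-component. By Lemmas~\ref{lem:lowering} and~\ref{lem:units},
\[
U_j=0\iff R_j=0.
\]
Proposition~\ref{prop:lines} says that at least one of $U_j$ and $R_j$ is zero. Hence both are zero, and \ref{A5} gives $z_j=0$. This contradicts the choice of $j$.
\end{proof}

\subsection{The parity}\label{ssec:parity}
We now work with the self-dual lattice $\cT$. Put $W:=\cT[1/p]$ and $A:=W/\cT$. We use two standard results.

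\begin{theorem}[Flach~{\cite[Theorems~1 and~2]{Flach}}]\label{thm:flach}
Let $p$ be odd, and let $T$ be an $\cO$-lattice with a continuous action of $\GS$, de Rham at $p$. Suppose that $T$ has a perfect, alternating, equivariant pairing with values in $\cO(1)$. Then
\[
H^1_f(\Q,T[1/p]/T)\cong(\cO[1/p]/\cO)^d\oplus B\oplus B,
\]
where $d=\dim H^1_f(\Q,T[1/p])$ and $B$ is a finite $\cO$-module.
\end{theorem}

Flach constructs a nondegenerate skew-symmetric pairing on the quotient by the maximal divisible subgroup. It is compatible with the action of $\cO$ by functoriality, and alternating because $p$ is odd. This gives the stated form.

\begin{lemma}\label{lem:lagrangians}
Let $H$ be a hyperbolic quadratic module of rank $2m$ over $\cO$.
\begin{enumerate}
\item If $X_1,X_2,X_3$ are Lagrangian subspaces of $\overline H$, then
\[
\dim(X_1\cap X_2)+\dim(X_2\cap X_3)+\dim(X_3\cap X_1)\equiv m\pmod 2.
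\]
\item If $Z_1,Z_2$ are Lagrangian direct summands of $H$, then
\[
\dim(\overline Z_1\cap\overline Z_2)\equiv\dim(Z_1[1/p]\cap Z_2[1/p])\pmod 2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The $\cO$-scheme of Lagrangians of $H$ is the disjoint union of two open and closed subschemes. Two Lagrangians over a field belong to the same one exactly when the dimension of their intersection is congruent to $m$ modulo $2$. This gives (1). It also gives (2), because $\operatorname{Spec}\cO$ is connected.
\end{proof}

Let $\cF\subseteq\overline\cT^+\oplus\overline\cT^-$ be the image of $H^1(\Q_\ell,\cT)$ in $H^1(\Q_\ell,\overline\cT)$. Give $\overline\cT^+\oplus\overline\cT^-$ the quadratic form $\overline Q(U,R):=-\langle U,R\rangle$.

\begin{proposition}\label{prop:local-parity}
The subspace $\cF$ is Lagrangian for $\overline Q$, and
\[
\dim(\cF\cap\overline\cT^+)\equiv m+\frac{1+a}{2}\pmod 2.
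\]
\end{proposition}

\begin{proof}
Since $\sigma^2\equiv1\pmod p$ on $\cT$, there is a $\sigma$-stable decomposition $\cT=\cT^+\oplus\cT^-$ with $\sigma\equiv\pm1\pmod\varpi$ on $\cT^\pm$. Both summands have rank $m$. Write $W^\pm:=\cT^\pm[1/p]$. Two eigenvectors of $\sigma$ are orthogonal unless their eigenvalues have product $\ell\equiv-1$. So $\cT^+$ and $\cT^-$ are isotropic, and they are in perfect duality. It follows that
\[
Q(U,R):=\langle U,\sigma R\rangle
\]
is a hyperbolic quadratic form on $\cT^+\oplus\cT^-$, with reduction $\overline Q$.

Let $\mathsf N$ be the operator $p\nu$ on $W$. We have $\sigma\mathsf N=\ell\,\mathsf N\sigma$, so $\mathsf N$ exchanges $W^+$ and $W^-$. Also
\[
\tau-1=C\mathsf N,\qquad C:=\sum_{i\ge0}\frac{\mathsf N^i}{(i+1)!}.
\]
Here $C$ is an automorphism of $\cT$ congruent to $1$ modulo $p$, since $p^i/(i+1)!\in p\Z_p$ for $i\ge1$.

By Proposition~\ref{prop:local}(2), every cocycle with values in $\cT$ has the form $g\mapsto(g-1)v$ with $v\in W$. Such a cocycle is integral exactly when $(\sigma-1)v\in\cT$ and $\mathsf Nv\in\cT$. Since $\sigma-1$ is invertible on $\cT^-$, the $W^-$-component of $v$ then lies in $\cT^-$ and contributes a coboundary. We may therefore take $v\in W^+$. Since $\sigma+1$ is invertible on $\cT^+$, we conclude that $\cF=\overline Z$, where
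\[
Z:=\bigl\{\bigl((\sigma^2-1)v,\ \mathsf Nv\bigr):v\in W^+\bigr\}\cap(\cT^+\oplus\cT^-).
\]
The map $v\mapsto((\sigma^2-1)v,\mathsf Nv)$ is injective on $W^+$, because $H^0(\Q_\ell,W)=0$. Hence $Z$ is a direct summand of rank $m$.

The form $b(v,v'):=\langle v,\mathsf Nv'\rangle$ is symmetric, since $\mathsf N$ is skew-adjoint and $\langle\ ,\ \rangle$ is alternating. It is also $\sigma$-invariant, since $\mathsf N\sigma=\ell^{-1}\sigma\mathsf N$ and $\sigma$ multiplies $\langle\ ,\ \rangle$ by $\ell$. Therefore
\[
Q\bigl((\sigma^2-1)v,\mathsf Nv\bigr)=\ell\,b\bigl((\sigma^2-1)v,\sigma v\bigr)=\ell\bigl(b(\sigma v,v)-b(v,\sigma v)\bigr)=0.
\]
So $Z$ is Lagrangian, and so is $\cF$.

Finally, $Z[1/p]\cap(W^+\oplus0)$ is isomorphic to $W^+\cap\Ker\mathsf N$. The kernel of $\mathsf N$ is the line on which $\sigma=a\ell^m$, and it lies in $W^+$ exactly when $a(-1)^m=1$. The dimension of the intersection is thus congruent to $m+(1+a)/2$ modulo $2$. Lemma~\ref{lem:lagrangians}(2) completes the proof.
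\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The inequality is Proposition~\ref{prop:upper}, so only the congruence remains.

Identify $A[\varpi]$ with $\overline\cT$. Since $A$ has no Galois invariants, $H^1(\GS,\overline\cT)=H^1(\GS,A)[\varpi]$. We determine the local conditions that cut out $H^1_f(\Q,A)[\varpi]$, using Proposition~\ref{prop:local}.
\begin{itemize}
\item At $p$, we have $H^2(\Q_p,F^+\cT)=0$. So $H^1_f(\Q_p,A)$ is the image of $H^1(\Q_p,F^+A)$, which is the kernel of the map to $H^1(\Q_p,A/F^+A)$. As $A/F^+A$ has no $G_p$-invariants, the induced condition is vanishing in $H^1(\Q_p,\overline\cT/F^+\overline\cT)$.
\item At $\ell$, we have $H^1_f(\Q_\ell,A)=0$ and $H^1(\Q_\ell,A)\cong H^2(\Q_\ell,\cT)$. The induced condition is the kernel of the connecting map $H^1(\Q_\ell,\overline\cT)\to H^2(\Q_\ell,\cT)$, which is $\cF$.
\item At the remaining places of $\Sigma$, the local $H^1$ of $\overline\cT$ is zero.
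\end{itemize}
Let $X$ be the image of $\bigoplus_{j=1}^m S_j\otimes\F$ in $H^1(\Q_\ell,\overline\cT)$. By \ref{A5}, we have $H^1_f(\Q,A)[\varpi]\cong X\cap\cF$. Theorem~\ref{thm:flach} then gives
\[
d_m\equiv\dim(X\cap\cF)\pmod 2.
\]

By Proposition~\ref{prop:lines}, $X$ is a sum of lines $M_j^\pm\otimes\F$, one for each $j$. So $X$ is Lagrangian for $\overline Q$, and $\dim(X\cap\overline\cT^+)=s_1+\dots+s_m$. Apply Lemma~\ref{lem:lagrangians}(1) to $X$, $\cF$ and $\overline\cT^+$. Together with Proposition~\ref{prop:local-parity}, it yields
\[
d_m\equiv m+(s_1+\dots+s_m)+m+\frac{1+a}{2}\equiv\frac{1+a}{2}+s_1+\dots+s_m\pmod 2.\qedhere
\]
\end{proof}

\section{Elliptic curves and newforms with minimal Selmer ranks}\label{sec:examples}
From now on $p=3$.
\begin{enumerate}
\item In \S\ref{ssec:criterion} we translate the hypotheses for elliptic curves and prove Corollary~\ref{cor:criterion}.
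\item In \S\ref{ssec:338} we verify them in conductor $338$ and prove Theorem~\ref{thm:338}.
\item In \S\ref{ssec:hida} we vary the weight and prove Corollary~\ref{cor:newforms}.
\end{enumerate}

\subsection{Elliptic curves at the prime three}\label{ssec:criterion}

\begin{lemma}\label{lem:curves}
Suppose that $E$ satisfies conditions \textup{(i)--(iv)} of Corollary~\ref{cor:criterion}. Let $\Sigma$ consist of $3$, $\infty$ and the bad primes. Then $T_3E$ satisfies \textup{\ref{A1}--\ref{A4}} in a suitable basis, with $\kappa=1$ and $a=a_\ell(E)$.
\end{lemma}

\begin{proof}
By (ii), $E$ is ordinary at $3$. By (i), $G_3$ preserves both of the given subgroups of order $3$. It acts on them by distinct characters, since exactly one of the two is ramified. One of the subgroups is therefore the $3$-torsion of the formal group $\widehat E$. Take $x$ to be a generator of $T_3\widehat E$, and let $y$ lift a generator of the other subgroup. This gives \ref{A1} and the triangular shape in \ref{A2}.

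On $G_3$ we have $\psi_j=\omega^j\overline\alpha$, where $\overline\alpha$ sends Frobenius to $a_3(E)\equiv-1$. This character is nontrivial for every $j$, so \ref{A2} holds. By Tate's uniformization, $T_3E$ has the required shape at $\ell$, and $E[9]$ is ramified at $\ell$ exactly when $9\nmid\operatorname{ord}_\ell\Delta$. This gives \ref{A3}. Condition (iv) is \ref{A4}.
\end{proof}

Since $\psi$ and $\psi'$ take values in $\{\pm1\}$, we have
\begin{equation}\label{eq:p3}
\psi_j=\psi\,\omega^{j-1}=\begin{cases}\psi& j\text{ odd},\\ \psi'& j\text{ even},\end{cases}
\qquad M_j\cong E[3]\otimes\omega^{j-1}\cong E[3].
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:criterion}]
It remains to check \ref{A5}. Let $z\in S_j$ be trivial at $\ell$, and put $F=\Q(\sqrt{-3})$. By the first isomorphism in~\eqref{eq:p3}, restriction to $F$ gives a class $z_F\in H^1(F,E[3])$. At the prime $w$ above $3$, this class comes from $H^1(F_w,\widehat E[3])$.

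The image of $H^1(F_w,\widehat E[3])$ is isotropic. It contains the local Kummer image, because $\#E(\F_3)$ is prime to $3$. Since the Kummer image is maximal isotropic, the two are equal. At the bad primes $z_F$ is locally trivial, by assumption and by Proposition~\ref{prop:local}(1). At all other primes it is unramified.

So $z_F$ lies in the $3$-Selmer group of $E/F$, and $z_F=0$ by (v). As $[F:\Q]=2$, it follows that $z=0$.
\end{proof}

\subsection{The curves of conductor 338}\label{ssec:338}
Let $E$ be the curve of Theorem~\ref{thm:338}. Completing the square, we may write it as
\begin{equation}\label{eq:model}
(2y+x+1)^2=4x^3+5x^2+14x-19.
\end{equation}
Its invariants are $c_4=-11\cdot13$, $c_6=13^2\cdot31$ and $\Delta=-2^3\cdot13^3$. Counting points gives
\[
\#E(\F_3)=5,\qquad \#E(\F_5)=9.
\]
In particular $a_3(E)=-1$, and $E(\Q)$ has no torsion. The rational point $(1,0)$ therefore has infinite order.

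The reduction at $2$ is multiplicative, with $\operatorname{ord}_2\Delta=3$, so $E$ has no complex multiplication. It is split because $-c_6\equiv1\pmod 8$. At $13$ the reduction is potentially good, with $\operatorname{ord}_{13}\Delta=3$. Inertia at $13$ thus acts on $T_3E$ through a cyclic group of order $4$ in $\mathrm{SL}_2(\Z_3)$, and the square of a generator is $-1$.

The $3$-division polynomial is
\[
3x^4+5x^3+21x^2-57x-36=(x^2+3x+12)(3x^2-4x-3).
\]
The roots $(2\pm\sqrt{13})/3$ of the second factor give two conjugate subgroups of order $3$, defined over
\[
K=\Q(\sqrt{13}).
\]
The prime $3$ splits in $K$, and $2$ is inert. By Lemma~\ref{lem:curves}, \ref{A1}--\ref{A4} hold with $\ell=2$, $a=1$ and $\Sigma=\{2,3,13,\infty\}$.

At $x=(2+\sqrt{13})/3$, the right-hand side of~\eqref{eq:model} equals
\[
\frac{26}{27}\bigl(13+11\sqrt{13}\bigr)=\bigl(13+4\sqrt{13}\bigr)\Bigl(\frac{7\sqrt{13}-13}{9}\Bigr)^2.
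\]
Put $L:=K(\beta)$ with $\beta^2=13+4\sqrt{13}$, and let $\chi$ be the quadratic character of $L/K$. Then $\{\psi,\psi'\}=\{\chi,\omega\chi\}$. We shall use the elements
\[
\theta:=\frac{1+\sqrt{13}}{2},\qquad \eta:=1+\theta,\qquad \gamma:=\frac{1+\beta}{2}.
\]
Here $\theta^2=\theta+3$, the element $\eta$ is a unit, and
\begin{equation}\label{eq:gamma}
\beta^2=\eta\,\theta\sqrt{13},\qquad \gamma^2-\gamma-2\eta=0.
\end{equation}

\begin{lemma}\label{lem:field}
\leavevmode
\begin{enumerate}
\item No prime of $K$ above $3$ or $13$ splits in $L$.
\item The class number of $L$ divides $2$.
\item The element $u:=\theta+\gamma$ is a unit with $N_{L/K}(u)=1$. It is not a cube modulo the prime $(\gamma)$ above $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By~\eqref{eq:gamma}, the primes $(\sqrt{13})$ and $(\theta)$ ramify in $L$. Modulo the other prime $(1-\theta)$ above $3$, we have $\sqrt{13}\equiv1$ and $\beta^2\equiv-1$. That prime is therefore inert.

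(2) The minimal polynomial of $\gamma$ over $K$ has squarefree discriminant $\beta^2$, of norm $-39$. Hence $\cO_L=\cO_K[\gamma]$, and $L$ has discriminant $-13^2\cdot39=-6591$. It has two real places and one complex place. Its Minkowski bound is
\[
\frac4\pi\cdot\frac{4!}{4^4}\sqrt{6591}<10.
\]
The primes $5$ and $7$ are inert in $K$, so the class group is generated by the primes above $2$ and $3$.

By~\eqref{eq:gamma}, $2\cO_L=(\gamma)(\gamma-1)$ is a product of two principal primes of norm $4$. Above $3$ there are the principal prime $(1-\theta)$ and a prime whose square is $(\theta)$. So the class group is generated by one element of order at most $2$.

(3) We have
\[
N_{L/K}(u)=(\theta+\gamma)(\theta+1-\gamma)=\theta^2+\theta-2\eta=1.
\]
In $\cO_L/(\gamma)=\cO_K/(2)=\F_4$, the unit $u$ reduces to $\theta$, a root of $T^2+T+1$. It therefore generates $\F_4^\times$.
\end{proof}

\begin{proposition}\label{prop:338}
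The map $H^1(\GS,E[3])\to H^1(\Q_2,E[3])$ is injective. Hence \textup{\ref{A5}} holds for $E$. Moreover, $s_j=0$ for odd $j$ and $s_j=1$ for even $j$.
\end{proposition}

\begin{proof}
Shapiro's lemma and Kummer theory give
\[
H^1(\Q,E[3])\cong H^1(K,\omega\chi)\cong(L^\times/L^{\times3})^-,
\]
where the superscript denotes the $(-1)$-eigenspace of $\Gal(L/K)$.

Let $\xi\in L^\times$ represent a class that is unramified outside $\Sigma$ and trivial at $2$. Then $\xi$ is a cube in both completions of $L$ above $2$, and its valuation is divisible by $3$ at every prime outside $\Sigma$. The primes above $3$ and $13$ are fixed by $\Gal(L/K)$, by Lemma~\ref{lem:field}(1). Since $\xi$ lies in the $(-1)$-eigenspace, its valuations at these primes are also divisible by $3$. So $(\xi)$ is the cube of an ideal. By Lemma~\ref{lem:field}(2), $\xi$ is a unit times a cube.

The unit groups of $L$ and $K$ have ranks $2$ and $1$, and their only roots of unity are $\pm1$. Hence $(\cO_L^\times/\cO_L^{\times3})^-$ has dimension one. By Lemma~\ref{lem:field}(3) it is spanned by $u$, which is not a local cube at $(\gamma)$. So $\xi$ is a cube. This proves the injectivity, and \ref{A5} follows from~\eqref{eq:p3}.

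Theorem~\ref{thm:main} now applies. The point $(1,0)$ shows that $d_1\ge1$. So $d_1=1$, and the congruence $d_1\equiv1+s_1$ gives $s_1=0$.

Let $z\in H^1(\GS,E[3])$ be the nonzero class defined by $u$. It is unramified at $2$, and so isotropic there. By global reciprocity, it is also isotropic in the hyperbolic plane
\[
H^1(\Q_3,E[3])=H^1(\Q_3,\psi)\oplus H^1(\Q_3,\psi').
\]
Its restriction at $3$ therefore lies in one of the two summands. This means that $z\in S_1$ or $z\in S_2$. Since $s_1=0$, we must have $z\in S_2$, and $s_2=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:338}]
Let $E'$ be the twist of $E$ by $13$. The twisting character is trivial on $G_K$ and takes the value $-1$ on Frobenius at $2$. So $E'$ satisfies \ref{A1}--\ref{A5}, with the same $\psi_j$, $S_j$ and $s_j$ as $E$, and with $a=-1$. For both curves, Theorem~\ref{thm:main} and Proposition~\ref{prop:338} give
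\begin{equation}\label{eq:final}
d_m\le1,\qquad (-1)^{d_m}=-a\,(-1)^{\lfloor m/2\rfloor}.
\end{equation}
The integer $\lfloor m/2\rfloor$ is even exactly when $2m-1\equiv\pm1\pmod 8$. This proves~\eqref{eq:338} and its counterpart for $E'$.

For the root numbers we use the local formulas collected in~\cite[\S4.3]{MW}. The factor of the $(2m-1)$st symmetric power is $(-1)^{m(m+1)/2}$ at infinity and $-a$ at $2$. At $13$ it is the $m$th power of the local root number of the curve. Since inertia has order $4$, that root number is $\bigl(\frac{-2}{13}\bigr)=-1$ by~\cite{Rohrlich}. The product of the three factors is
\[
-a\,(-1)^{m(m+3)/2}=-a\,(-1)^{\lfloor m/2\rfloor},
\]
which agrees with~\eqref{eq:final}.
\end{proof}

\subsection{Variation in the weight}\label{ssec:hida}

\begin{proof}[Proof of Corollary~\ref{cor:newforms}]
Let $f$ be the newform attached to $E$, and let $\rho$ be the representation on $T_3E$, in the basis chosen above. The ordinary $3$-stabilization of $f$ lies in a $3$-adic family of ordinary eigenforms of tame level $338$. This family is \'etale over weight space at that point; see~\cite{Hida,Wiles}, or~\cite[Corollary~B5.7.1]{Coleman}. The point is rational over $\Q_3$, so near it the family is parametrized by the weight, with coefficients in $\Q_3$.

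Take $N\ge1$ large, and let $k>2$ satisfy $k\equiv2\pmod{4\cdot3^N}$. The member of weight $k$ is classical, with trivial character. Being ordinary of weight greater than $2$, it is old at $3$. It therefore comes from a newform $f_k$ of level dividing $338$. Under the given $3$-adic embedding, the Hecke eigenvalues of $f_k$ lie in $\Z_3$. At primes outside $\Sigma$ they are congruent modulo $9$ to those of $f$.

Let $\rho_k$ be the twist by $\varepsilon^{1-k/2}$ of the Galois representation of $f_k$, so that $\det\rho_k=\varepsilon$. The twisting character is trivial modulo $9$, since $6\mid k/2-1$. The representation $\overline\rho$ is absolutely irreducible. By~\cite{Carayol}, $\rho_k$ can therefore be realized over $\Z_3$ in such a way that
\[
\rho_k\equiv\rho\pmod 9.
\]

This congruence gives \ref{A1} and \ref{A4}. It also shows that $\rho_k\bmod 9$ is ramified at $2$, and that $\rho_k$ has no inertia invariants at $13$. So $f_k$ has level exactly $338$. Since $2$ exactly divides the level and the character is trivial, $f_k$ is an unramified twist of the Steinberg representation at $2$. In particular $f_k$ has no complex multiplication, and \ref{A3} holds. Frobenius acts on the image of $\overline\nu$ by $-a$, so the sign $a$ is determined by $\rho_k\bmod 9$. Thus $a=1$.

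At $3$, the representation $\rho_k$ is crystalline and ordinary, with $\kappa=k/2$. As $\kappa$ is odd, its ordinary line reduces to the line of $\overline\rho|_{G_3}$ with ramified character, which is the first coordinate axis. After a change of basis congruent to $1$ modulo $3$, hypothesis \ref{A2} holds.

Finally, \ref{A5} and the numbers $s_j$ depend only on $\overline\rho$, so Proposition~\ref{prop:338} applies to $\rho_k$. Theorem~\ref{thm:main} gives~\eqref{eq:338}.
\end{proof}

\begin{thebibliography}{KMR13}

\bibitem[AW13]{AW}
K.~Ardakov and S.~Wadsley, \emph{On irreducible representations of compact $p$-adic analytic groups}, Ann. of Math. \textbf{178} (2013).

\bibitem[BK90]{BK}
S.~Bloch and K.~Kato, \emph{$L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift, Vol.~I, Birkh\"auser, 1990.

\bibitem[BST97]{BST}
J.~Buhler, C.~Schoen and J.~Top, \emph{Cycles, $L$-functions and triple products of elliptic curves}, J. Reine Angew. Math. \textbf{492} (1997).

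\bibitem[Car94]{Carayol}
H.~Carayol, \emph{Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet}, Contemp. Math. \textbf{165} (1994).

\bibitem[Col97]{Coleman}
R.~Coleman, \emph{$p$-adic Banach spaces and families of modular forms}, Invent. Math. \textbf{127} (1997).

\bibitem[Fla90]{Flach}
M.~Flach, \emph{A generalisation of the Cassels--Tate pairing}, J. Reine Angew. Math. \textbf{412} (1990).

\bibitem[Fu24]{Fu}
W.~Fu, \emph{Sharp bounds on multiplicities of Bianchi modular forms}, Ann. of Math. \textbf{200} (2024).

\bibitem[Hid86]{Hida}
H.~Hida, \emph{Galois representations into $\GL_2(\Z_p[[X]])$ attached to ordinary cusp forms}, Invent. Math. \textbf{85} (1986).

\bibitem[KMR13]{KMR}
Z.~Klagsbrun, B.~Mazur and K.~Rubin, \emph{Disparity in Selmer ranks of quadratic twists of elliptic curves}, Ann. of Math. \textbf{178} (2013).

\bibitem[LZ23]{LZ}
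D.~Loeffler and S.~L.~Zerbes, \emph{On the Bloch--Kato conjecture for the symmetric cube}, J. Eur. Math. Soc. \textbf{25} (2023).

\bibitem[MR07]{MR}
B.~Mazur and K.~Rubin, \emph{Finding large Selmer rank via an arithmetic theory of local constants}, Ann. of Math. \textbf{166} (2007).

\bibitem[MS]{MazurStein}
B.~Mazur and W.~Stein, \emph{How explicit is the Explicit Formula?}, notes for a talk at the AMS Special Session on Arithmetic Statistics.

\bibitem[MW06]{MW}
P.~Martin and M.~Watkins, \emph{Symmetric powers of elliptic curve $L$-functions}, Algorithmic Number Theory (ANTS VII), Springer, 2006; arXiv:math/0604095.

\bibitem[Nek15]{Nekovar}
J.~Nekov\'a\v{r}, \emph{Compatibility of arithmetic and algebraic local constants (the case $\ell\ne p$)}, Compos. Math. \textbf{151} (2015).

\bibitem[NT21]{NT21}
J.~Newton and J.~A.~Thorne, \emph{Symmetric power functoriality for holomorphic modular forms, II}, Publ. Math. IH\'ES \textbf{134} (2021).

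\bibitem[NT23]{NT23}
J.~Newton and J.~A.~Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. \textbf{25} (2023).

\bibitem[PR12]{PR}
B.~Poonen and E.~Rains, \emph{Random maximal isotropic subspaces and Selmer groups}, J. Amer. Math. Soc. \textbf{25} (2012).

\bibitem[Roh93]{Rohrlich}
D.~Rohrlich, \emph{Variation of the root number in families of elliptic curves}, Compos. Math. \textbf{87} (1993).

\bibitem[Sar07]{Sarnak}
P.~Sarnak, \emph{Letter to Barry Mazur on ``Chebyshev's bias'' for $\tau(p)$}, November 2007.

\bibitem[SU06]{SU}
C.~Skinner and E.~Urban, \emph{Vanishing of $L$-functions and ranks of Selmer groups}, Proceedings of the International Congress of Mathematicians (Madrid, 2006), Vol.~II, 473--500.

\bibitem[Wan19]{Wan}
X.~Wan, \emph{Iwasawa theory for $\mathrm U(r,s)$, Bloch--Kato conjecture and functional equation}, arXiv:1908.07205.

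\bibitem[Wil88]{Wiles}
A.~Wiles, \emph{On ordinary $\lambda$-adic representations associated to modular forms}, Invent. Math. \textbf{94} (1988).

\bibitem[Zeh26]{Zehavi}
S.~Zehavi, \emph{The Chabauty--Kim dimension inequality via noncommutative Iwasawa theory}, arXiv:2611.18218.

\end{thebibliography}
\end{document}
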